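# Fixed points of ℓ₁-contractions and equilibria of polymatroid congestion games in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds an ε-approximate fixed point of any ℓ₁-nonexpansive map $f:[0,1]^d\to[0,1]^d$ in time polynomial in $d$ and $\log(1/\varepsilon)$. The map is a black box and need not be monotone, separable or smooth. We also show that the equilibrium loads of an atomic splittable polymatroid congestion game are, after a small regularization, the fixed point of an ℓ₁-contraction. This gives a polynomial-time algorithm for these games with arbitrary convex player-specific costs. No such algorithm was known even for parallel links.

## 1. Introduction

### 1.1 Best previous results

**Congestion games.** Harks and Timmermans [1] asked when the outcome of an atomic splittable congestion game can be predicted. They proved that equilibria are unique for bidirectional flow polymatroids. Harks [2] recently proved uniqueness for all polymatroids. The remaining question is whether the equilibrium can be computed efficiently. The best known algorithms were the following.

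| Strategy spaces | Costs | Running time |
|---|---|---|
| Polymatroids [3] | Convex, with Lipschitz derivative | Pseudo-polynomial, and polynomial in $1/\varepsilon$ |
| Parallel links [4] | Smooth convex, common to all players | Exponential in the number of players or of links |
| Polymatroids [2] | Affine | Polynomial, and exact |
| Singletons, in network Cournot form [5] | Explicit polynomials | Polynomial in the input size and $\log(1/\varepsilon)$ |

Some restriction on the strategy spaces is needed. On general networks the problem is PPAD-complete already for player-specific affine costs [6].

**Contractions.** A map is a *$(1-\gamma)$-contraction* if it is $(1-\gamma)$-Lipschitz, and *nonexpansive* if it is $1$-Lipschitz. Finding the fixed point of a contraction is one of the problems that motivated the class CLS [7]. Banach iteration takes time proportional to $1/\gamma$, and in applications $\gamma$ is often exponentially small.

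Running time $\operatorname{poly}(d,\log\frac1\varepsilon,\log\frac1\gamma)$ is known for $\ell_2$ [8], for $\ell_p$ with fixed even $p$ [9], and for $\ell_\infty$ [10].

For $\ell_1$, Haslebacher, Lill, Schnider and Weber [11] showed that polynomially many *queries* suffice, but their query points are not known to be computable in polynomial time. The known time bounds that are polylogarithmic in $1/\varepsilon$ and $1/\gamma$ are exponential in $d$; see [9, 12]. Haslebacher [13] reduced the ARRIVAL problem to ℓ₁-contraction, and Fan and Kim [14] recently solved that special case in polynomial time.

### 1.2 New results

Throughout, $\|\cdot\|$ is the ℓ₁-norm. Real functions are given by oracles that return a dyadic approximation, of any requested precision, at a rational point. Running times count bit operations and oracle calls. We take $0<\varepsilon<1$.

**Theorem 1.** *There is a deterministic algorithm that, given an ℓ₁-nonexpansive map $f:[0,1]^d\to[0,1]^d$, finds $x$ with $\|x-f(x)\|\le\varepsilon$ in time $\operatorname{poly}(d,\log\frac1\varepsilon)$.*

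*If $f$ is a $(1-\gamma)$-contraction, a point within distance $\varepsilon$ of its fixed point can be found in time $\operatorname{poly}(d,\log\frac1\varepsilon,\log\frac1\gamma)$.*

A *polymatroid congestion game* has $n$ players and a set $E$ of $m$ resources. Player $i$ has a normalized, monotone, submodular function $\rho_i:2^E\to\mathbb Q$, given by an exact value oracle. She chooses a point $x_i$ of the base polytope
$$B_i=\{y\in\mathbb R_{\ge0}^E:\ y(U)\le\rho_i(U)\text{ for all }U\subseteq E,\ \ y(E)=\rho_i(E)\}.$$
The load of resource $e$ is $t_e=\sum_i x_{i,e}$, and player $i$ pays
$$C_i(x)=\sum_e x_{i,e}\,c_{i,e}(t_e).$$

Let $D$ and $L$ be positive integers with $D\ge\sum_i\rho_i(E)$. Assume that every $c_{i,e}:[0,D]\to[0,L]$ is nondecreasing and $L$-Lipschitz.

**Theorem 2.** *In each case below, a feasible rational profile $x$ with the stated property can be computed deterministically in time polynomial in $n$, $m$, $\log(DL/\varepsilon)$ and the bit length of the rank values.*

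*(a) If the costs are convex: no player can lower her cost by more than $\varepsilon$. Differentiability is not required.*

*(b) If the costs are convex and differentiable, and the derivatives are $L$-Lipschitz, at least $1/L$, and given by oracles: $x$ is within distance $\varepsilon$ of the unique Nash equilibrium.*

*(c) Without convexity: $x$ is an ε-Wardrop equilibrium of the nonatomic game, meaning that $\sum_e c_{i,e}(t_e)(x_{i,e}-y_e)\le\varepsilon$ for all $i$ and all $y\in B_i$.*

Theorem 1 also solves nonlinear diagonally dominant systems of equations.

**Corollary 3.** *Let $G:[0,1]^d\to\mathbb R^d$ be $L$-Lipschitz, with $G_i\le0$ where $x_i=0$ and $G_i\ge0$ where $x_i=1$. Suppose that raising any one coordinate $x_i$ produces a change $\Delta G$ with $\Delta G_i\ge\sum_{j\ne i}|\Delta G_j|$. Then a point with $\|G(x)\|\le\varepsilon$ can be found in time $\operatorname{poly}(d,\log(L/\varepsilon))$.*

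The dominance condition holds, for example, for the excess supply of a market with weak gross substitutes in which total excess supply is nondecreasing in each price.

### 1.3 The idea

Let $h$ be the fixed point of a contraction $f$, and put $g(x)=x-f(x)$. Every $x\ne h$ satisfies $\langle\operatorname{sign}(x-h),g(x)\rangle>0$. This sign vector is constant on any box that misses $h$ in every coordinate. So if the values of $g$ on a box average to zero, at least one side of the box contains the corresponding coordinate of $h$.

We maintain a nonuniform grid with polynomially many values per coordinate, and find such a box that is only a few cells wide. We do not know which side is correct, so we refine all of them. Section 2 shows that polynomially many refinements suffice.

Section 3 finds the box. It moves probability mass between neighbouring grid points until $g$ has mean almost zero. The mass is always taken from the trailing end of the distribution, which keeps the distribution concentrated.

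The adaptive grid was suggested by Fan and Kim [14], who keep the routing functions of ARRIVAL exact on selected periods and average them elsewhere. Distributions with $\mathbb E[x-f(x)]\approx0$ are the "fixed points in expectation" of [15]. The essential additional property here is concentration.

## 2. Refining the grid

Fix an integer $N$ with $2^N\ge100d$, and put
$$\delta=2^{-N},\qquad w=8N.$$
A *grid* is a set $\Gamma=\{0=z_0<z_1<\dots<z_K=1\}$ of multiples of $\delta$. Its *cells* are the intervals $[z_{k-1},z_k]$.

**Proposition 4.** *Let $f:[0,1]^d\to[0,1]^d$ be nonexpansive and let $g(x)=x-f(x)$. Given a grid $\Gamma$ with $K$ cells, one can compute in time $\operatorname{poly}(d,K,N)$ a probability distribution $\pi$ on at most $3d+1$ points of $\Gamma^d$ such that:*

1. *$\|\mathbb E_\pi\, g\|\le\delta$.*
2. *For each $i$, the smallest interval $W_i$ containing the $i$-th coordinates of all support points spans at most $w$ cells.*

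We prove this in Section 3.

### Proof of Theorem 1

Call the given nonexpansive map $f_0$. Put $\gamma=\varepsilon/(4d)$ and $f=(1-\gamma)f_0$. Then $f$ is a $(1-\gamma)$-contraction of the cube, and $\|f-f_0\|\le\varepsilon/4$ everywhere. Let $h$ be the fixed point of $f$. Choose $N=O(\log(2d/\varepsilon))$ so that $2^N\ge100d$ and
$$(dw+1)\delta\le\gamma\varepsilon/8. \tag{1}$$

**Algorithm.** Start with $\Gamma=\{0,1\}$. Perform $2dwN+1$ rounds of the following steps.

1. Apply Proposition 4 to $f$ and $\Gamma$. Record the support points of $\pi$.
2. Bisect every cell of length greater than $\delta$ that is contained in some $W_i$.

Finally, estimate $\|x-f_0(x)\|$ to within $\varepsilon/4$ at every recorded point, and output the point with the smallest estimate.

Each round adds at most $dw$ cells. Hence $K=O(d^2N^3)$ throughout, and the running time is polynomial.

**Correctness.** All cells are dyadic intervals. Call a dyadic interval $I\subseteq[0,1]$ *relevant* if $|I|>\delta$ and, for some $i$,
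$$I\subseteq\big[h_i-w|I|,\ h_i+w|I|\big].$$
There are $N$ possible lengths. For each length and each $i$, at most $2w$ intervals qualify. So there are at most $2dwN$ relevant intervals. An interval is bisected at most once, so in some round no relevant interval is bisected. Fix such a round.

We claim that in this round, for every $i$,
$$h_i\notin W_i\quad\text{or}\quad |W_i|\le w\delta. \tag{2}$$
Suppose that $h_i\in W_i$ and $|W_i|>w\delta$. The longest cell $I$ in $W_i$ has $|I|\ge|W_i|/w>\delta$, so it is bisected. It is also relevant, because $I\subseteq W_i\subseteq[h_i-w|I|,h_i+w|I|]$. This contradiction proves (2).

Put $s_i=1$ if $W_i$ lies above $h_i$, put $s_i=-1$ if it lies below $h_i$, and put $s_i=0$ if it contains $h_i$. By (2), every support point $x$ satisfies
$$\langle s,x-h\rangle\ge\|x-h\|-dw\delta.$$
Since $\|s\|_\infty\le1$ and $f(h)=h$, it follows that
$$\langle s,g(x)\rangle=\langle s,x-h\rangle-\langle s,f(x)-f(h)\rangle\ \ge\ \gamma\|x-h\|-dw\delta.$$
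The vector $s$ is the same for all support points. Taking expectations gives
$$\gamma\,\mathbb E_\pi\|x-h\|\le\|\mathbb E_\pi\, g\|+dw\delta\le(dw+1)\delta.$$

By (1), some recorded point has $\|x-h\|\le\varepsilon/8$. It satisfies $\|x-f(x)\|\le\varepsilon/4$, and hence $\|x-f_0(x)\|\le\varepsilon/2$. The output therefore has residual at most $\varepsilon$.

For the second statement, suppose $f_0$ is a $(1-\gamma_0)$-contraction with fixed point $h_0$. Then $\gamma_0\|x-h_0\|\le\|x-f_0(x)\|$ for all $x$. So it suffices to run the algorithm with accuracy $\gamma_0\varepsilon$. ∎

### Proof of Corollary 3

Put $f(x)=x-G(x)/L$. The boundary conditions and the Lipschitz bound give $-L(1-x_i)\le G_i(x)\le Lx_i$, so $f$ maps the cube to itself. If $x_i$ is raised by $s$, then $0\le\Delta G_i\le Ls$, and
$$\|\Delta f\|=s-\frac{\Delta G_i}{L}+\sum_{j\ne i}\frac{|\Delta G_j|}{L}\le s.$$
Changing one coordinate at a time shows that $f$ is nonexpansive. Apply Theorem 1 with accuracy $\varepsilon/L$. ∎

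## 3. Proof of Proposition 4

We use the parameters
$$M=3d+1,\qquad T=(3N+1)\big(40d^2M^2(K+w)+1\big),\qquad \tau=\delta^7/T.$$
Here $M$ bounds the support size, $T$ will bound the number of iterations, and $\tau$ is a rounding precision. Note that $M\le4d$, $\delta\le1/(100d)$, $w\ge56$ and $K+w\le2/\delta$.

### 3.1 Index space

We work with the indices of grid points. For $v\in\mathbb Z^d$, define $x(v)\in\Gamma^d$ by $x(v)_i=z_{v_i}$, where $z_k=0$ for $k<0$ and $z_k=1$ for $k>K$.

When $v$ is first needed, compute and store a vector $\hat g(v)$, with dyadic entries of $O(N)$ bits, such that
$$\|\hat g(v)-g(x(v))\|\le\delta^3/4.$$
For $\delta^3\le\kappa\le1$, define
$$G_\kappa(v)=\hat g(v)+\kappa v.$$
The regularizing term is linear in the *index*. Thus crossing a cell has the same effect on it whatever the length of the cell.

A *direction* is a pair $u=(i,\sigma)$ with $i\in\{1,\dots,d\}$ and $\sigma\in\{+1,-1\}$. Let $\mathbf e_i$ be the $i$-th unit vector.

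**Lemma 5.** *For each of the $2d$ directions $u=(i,\sigma)$, choose any $v^u\in\mathbb Z^d$ and put*
$$c^u=G_\kappa(v^u+\sigma\mathbf e_i)-G_\kappa(v^u).$$
*Then the convex hull of the vectors $c^u$ contains the ℓ₁-ball of radius $\kappa/2$ about the origin.*

*Proof.* Passing from $v^u$ to $v^u+\sigma\mathbf e_i$ changes $x(v)$ by $\sigma s\mathbf e_i$ for some $s\ge0$. It changes $g$ by $\Delta g=\sigma s\mathbf e_i-\Delta f$, where $\|\Delta f\|\le s$. Hence
$$\sigma\Delta g_i-\sum_{j\ne i}|\Delta g_j|\ge s-\|\Delta f\|\ge0.$$
Including the regularizer and the two evaluation errors gives
$$\sigma c^u_i-\sum_{j\ne i}|c^u_j|\ \ge\ \kappa-\delta^3/2\ \ge\ \kappa/2.$$

Given a nonzero $y\in\mathbb R^d$, choose $i$ with $|y_i|=\|y\|_\infty$ and put $\sigma=\operatorname{sign}y_i$. Then $\langle y,c^{(i,\sigma)}\rangle\ge(\kappa/2)\|y\|_\infty$. The right side is the maximum of $\langle y,\cdot\rangle$ on the ball. So no hyperplane strictly separates a point of the ball from the convex hull. ∎

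The points $v^u$ may differ from one direction to another. We use this freedom to keep the distribution concentrated.

### 3.2 The procedure

We maintain a probability distribution $\nu$ on at most $M$ points of $\mathbb Z^d$. Its *residual*, *exponential moments* and *spreads* are
$$r=\mathbb E_\nu\, G_\kappa(v),\qquad Z_{i,\sigma}=\mathbb E_\nu\,2^{-\sigma v_i},\qquad S_i=Z_{i,+1}\,Z_{i,-1}.$$
By Cauchy–Schwarz, $S_i\ge1$.

Start with the point mass at $0$. Run one *phase* for each of the $3N+1$ values $\kappa=1,\frac12,\frac14,\dots,\delta^3$, carrying $\nu$ from one phase to the next. Within a phase, repeat the following *iteration* while $\|r\|>\kappa$.

1. **Choose donors.** For each direction $u=(i,\sigma)$, let $v^u$ be a support point maximizing $\nu(v)2^{-\sigma v_i}$. Write $\nu_u=\nu(v^u)$.

2. **Combine directions.** By linear programming, find $\lambda_u\ge0$ with
$$\sum_u\lambda_u=1,\qquad\sum_u\lambda_uc^u=-\frac\kappa2\,\frac r{\|r\|}.$$
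Lemma 5 guarantees a solution.

3. **Move mass.** Let $\theta$ be the largest number such that
$$\theta\le\frac{2\|r\|}\kappa\qquad\text{and}\qquad\theta\lambda_u\le\frac{\nu_u}{2d}\ \text{ for all }u.$$
For all $u=(i,\sigma)$ simultaneously, move mass $\theta\lambda_u$ from $v^u$ to $v^u+\sigma\mathbf e_i$. Call the move *full* if $\theta=2\|r\|/\kappa$.

4. **Compress.** Reweight the support so that at most $M$ points have positive weight, keeping the total mass, $r$ and all $Z_{i,\sigma}$ unchanged.

5. **Round.** Round each weight down to a multiple of $\tau$, and renormalize.

Step 3 leaves all weights nonnegative, since a point is the donor for at most $2d$ directions. Step 4 imposes $3d+1=M$ linear equations on nonnegative weights. Any vertex of the resulting polytope has at most $M$ positive entries, and a vertex can be found in polynomial time.

### 3.3 One iteration

Define the potential
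$$\Psi=\frac{2M}\kappa\|r\|+\sum_{i=1}^d\ln S_i\ \ge\ 0.$$

**Lemma 6.** *Let primes denote values immediately after Step 3.*

*(a) $S_i'\le\max\{S_i,\,6M^2\}$ for every $i$.*

*(b) If the move is full, then $r'=0$. Otherwise $\Psi'\le\Psi-\dfrac1{4dM}$.*

*Proof.* For $u=(i,\sigma)$, put
$$\alpha_u=\frac{2^{-\sigma v^u_i}}{Z_{i,\sigma}},\qquad\beta_u=\frac{2^{\sigma v^u_i}}{Z_{i,-\sigma}}.$$
The donor contributes the largest of at most $M$ terms of $Z_{i,\sigma}$, and it contributes one term of $Z_{i,-\sigma}$. Also $\nu_u\le1$ and $\alpha_u\beta_u=1/S_i$. Therefore
$$\nu_u\alpha_u\ge\frac1M,\qquad\nu_u\beta_u\le1,\qquad\alpha_u\ge\frac1M,\qquad\beta_u\le\frac M{S_i}\le M. \tag{3}$$

A move in direction $(i,\sigma)$ halves $2^{-\sigma v_i}$ and doubles $2^{\sigma v_i}$ for the mass that is moved. It does not affect the moments of other coordinates. Thus
$$\frac{Z'_{i,\sigma}}{Z_{i,\sigma}}=1-\tfrac12\theta\lambda_{i,\sigma}\alpha_{i,\sigma}+\theta\lambda_{i,-\sigma}\beta_{i,-\sigma}.$$
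Using $\ln(1+y)\le y$, we obtain
$$\ln S_i'-\ln S_i\le\sum_{\sigma=\pm1}\theta\lambda_{i,\sigma}\left(\beta_{i,\sigma}-\tfrac12\alpha_{i,\sigma}\right). \tag{4}$$

(a) If $S_i\ge2M^2$, then (3) gives $\beta_{i,\sigma}\le1/(2M)\le\alpha_{i,\sigma}/2$, so $S_i'\le S_i$.

Suppose instead that $S_i<2M^2$. We have $\theta\lambda_u\beta_u\le\nu_u\beta_u/(2d)\le1/(2d)$, so the right side of (4) is at most $1$. Hence $S_i'\le3S_i<6M^2$.

(b) By linearity,
$$r'=r+\theta\sum_u\lambda_uc^u=\Big(1-\frac{\theta\kappa}{2\|r\|}\Big)r.$$
A full move therefore gives $r'=0$. In every case, the first term of $\Psi$ falls by exactly $M\theta$.

By (3) and (4), the second term of $\Psi$ rises by at most $M\theta-\frac12\sum_u\theta\lambda_u\alpha_u$. Hence
$$\Psi'\le\Psi-\tfrac12\sum_u\theta\lambda_u\alpha_u.$$
If the move is not full, then $\theta\lambda_u=\nu_u/(2d)$ for some $u$. For this $u$, (3) gives $\frac12\theta\lambda_u\alpha_u\ge1/(4dM)$. ∎

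Compression changes none of $r$, $S_i$ and $\Psi$. Next we check that rounding is harmless.

**Lemma 7.** *During the first $T$ iterations, counted over all phases, $S_i\le\delta^{-2}$ for every $i$. Each of these iterations either ends its phase or lowers $\Psi$ by at least $1/(8dM)$.*

*Proof.* In these iterations every support point has $\|v\|\le T$. Hence $\|G_\kappa(v)\|\le d+1+T\le2T$.

Step 5 changes $\nu$ by at most $2M\tau$ in ℓ₁, so it changes $r$ by at most $4MT\tau\le\delta^6$. It multiplies each weight by at most $(1-M\tau)^{-1}$, so it raises each $\ln S_i$ by at most $4M\tau$.

Initially $S_i=1$. By Lemma 6(a) and induction,
$$S_i\le6M^2\exp(4M\tau T)\le12M^2\le\delta^{-2}.$$

After a full move and rounding, $\|r\|\le\delta^6\le\kappa$, so the phase ends. After any other move, rounding raises $\Psi$ by at most
$$\frac{2M\delta^6}{\kappa}+4dM\tau\le2\delta^2\le\frac1{8dM}.$$
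Lemma 6(b) now gives the claim. ∎

### 3.4 Concentration

Consider a distribution $\nu$ with $S_i\le\delta^{-2}$. Define the real interval
$$J_i=\big[-\log_2Z_{i,+1}-3N,\ \ \log_2Z_{i,-1}+3N\big].$$
Its length is $6N+\log_2S_i$. Jensen's and Markov's inequalities, applied to $2^{v_i}$ and $2^{-v_i}$, give
$$|J_i|\le w,\qquad\mathbb E\,v_i\in J_i,\qquad\Pr[v_i\notin J_i]\le2\delta^3. \tag{5}$$

**Lemma 8.** *If $\|r\|\le\kappa$ and $S_i\le\delta^{-2}$ for all $i$, then $\|\mathbb E\,v\|\le d(K+w)$.*

*Proof.* Suppose $\mathbb E\,v_i>K+w$. By (5), $J_i\subset(K,\infty)$, so $x(v)_i=1$ with probability at least $1-2\delta^3$.

We have $g_i(x)\ge0$ when $x_i=1$, and $g_i(x)\ge-1$ always. Hence
$$\mathbb E\,\hat g_i\ge-2\delta^3-\delta^3/4\ge-3\kappa.$$
Then $r_i>\kappa(K+w-3)>\kappa$, a contradiction.

Symmetrically, $\mathbb E\,v_i<-w$ would give $r_i<\kappa(3-w)<-\kappa$. So $-w\le\mathbb E\,v_i\le K+w$ for every $i$. ∎

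### 3.5 Running time

Within the first $T$ iterations, every phase starts with $\|r\|/\kappa\le2d(K+w)$. For the first phase this follows from $\|r\|\le d+1$. For a later phase, the preceding phase had parameter $2\kappa$ and ended with residual at most $2\kappa$. Halving the parameter changes the residual by $-\kappa\,\mathbb E\,v$. So Lemma 8 gives
$$\|r\|\le2\kappa+\kappa\,d(K+w)\le2\kappa\,d(K+w).$$

Each phase therefore starts with
$$\Psi\le4Md(K+w)+d\ln\delta^{-2}\le5Md(K+w).$$
Since $\Psi\ge0$, Lemma 7 limits the phase to $40d^2M^2(K+w)+1$ iterations. By the definition of $T$, all $3N+1$ phases finish within $T$ iterations.

Bit lengths stay bounded. At the start of each iteration the weights have a common denominator at most $1/\tau$, and all indices satisfy $\|v\|\le T$. Thus the weights, the numbers $2^{\pm v_i}$ and the vectors $G_\kappa(v)$ have length $\operatorname{poly}(d,K,N)$. An iteration makes at most $2d$ oracle calls and solves two linear programs of polynomial size.

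### 3.6 The output

At the end $\kappa=\delta^3$. By Lemma 8 and $K+w\le2/\delta$,
$$\|\mathbb E_\nu\,g(x(v))\|\le\|r\|+\kappa\|\mathbb E\,v\|+\delta^3/4\le2\delta^3+2d\delta^2.$$

Condition $\nu$ on the event that $v_i\in J_i$ for all $i$. This event is decided by the rational inequalities $2^{-\sigma v_i}\le\delta^{-3}Z_{i,\sigma}$. Let $\pi$ be the resulting distribution of $x(v)$.

By (5), conditioning discards mass at most $2d\delta^3$. Since $\|g\|\le d$, it changes the mean of $g$ by at most $4d^2\delta^3$. Therefore
$$\|\mathbb E_\pi\, g\|\le2\delta^3+2d\delta^2+4d^2\delta^3\le\delta.$$
In each coordinate, the remaining indices differ by at most $w$. So each $W_i$ spans at most $w$ cells. This proves Proposition 4 and completes the proof of Theorem 1. ∎

## 4. Polymatroid congestion games

We use two standard facts about the base polytope $B$ of a polymatroid with rank function $\rho$.

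- **(F1)** A point $x\in B$ minimizes $\langle p,\cdot\rangle$ over $B$ if and only if every set $A=\{e:p_e\le\lambda\}$, $\lambda\in\mathbb R$, is *tight*, that is, $x(A)=\rho(A)$. This is the optimality condition of Edmonds' greedy algorithm [16].

- **(F2)** A function $\sum_e(a_ey_e+\frac12b_ey_e^2)$ with rational $a_e$ and rational $b_e>0$ can be minimized exactly over $B$ in polynomial time, given a value oracle for a rational $\rho$. This follows from Fujishige's decomposition algorithm [16] and polynomial-time submodular function minimization [17].

The next lemma is a form of the well-known substitutes property of polymatroids; compare [18]. We include a proof.

**Lemma 9.** *Let $x$ minimize $\langle p,\cdot\rangle$ over $B$, and let $x'$ minimize $\langle p',\cdot\rangle$ over $B$. Put $R=\{e:p'_e<p_e\}$. Then $x'(R)\ge x(R)$.*

*Proof.* If $A$ is tight for $y\in B$ and $U\subseteq E$, then submodularity gives
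$$y(A\setminus U)\ge\rho(A)-\rho(A\cap U)\ge\rho(A\cup U)-\rho(U). \tag{6}$$

Start with $U=\emptyset$, and go through the entries $\lambda$ of $p$ and $p'$ in increasing order. For each $\lambda$, first add $\{e:p_e\le\lambda\}$ to $U$, and then add $\{e:p'_e\le\lambda\}$. By (F1), inequality (6) applies to additions of the first kind with $y=x$, and to additions of the second kind with $y=x'$.

An element enters $U$ in an addition of the second kind exactly when it belongs to $R$. Summing the inequalities gives
$$x(E\setminus R)+x'(R)\ge\rho(E)=x(E),$$
which is the claim. ∎

**Proposition 10.** *Let $\Lambda\ge1$. Let $a_{i,e},b_{i,e}:[0,D]\to[0,\Lambda]$ be nondecreasing and $\Lambda$-Lipschitz, with $b_{i,e}\ge1/\Lambda$. Put*
$$\mu_{i,e}(z,t)=a_{i,e}(t)+z\,b_{i,e}(t).$$
*There is exactly one feasible profile $x^*$, with loads $t^*$, such that*
$$\sum_e\mu_{i,e}(x^*_{i,e},t^*_e)\,(y_e-x^*_{i,e})\ge0\qquad\text{for all }i\text{ and }y\in B_i. \tag{7}$$
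*A feasible rational profile within distance $\varepsilon$ of $x^*$ can be computed in time polynomial in $n$, $m$, $\log(D\Lambda/\varepsilon)$ and the bit length of the rank values.*

*Proof.* For a vector $q\in[0,D]^E$ of conjectured loads, let $X_i(q)$ be the unique minimizer over $B_i$ of
$$\sum_e\Big(a_{i,e}(q_e)\,y_e+\tfrac12b_{i,e}(q_e)\,y_e^2\Big).$$
By the first-order condition, $x=X_i(q)$ if and only if $x$ minimizes $\langle p,\cdot\rangle$ over $B_i$, where $p_e=\mu_{i,e}(x_e,q_e)$. So the solutions of (7) correspond bijectively to the solutions of $q=\sum_iX_i(q)$.

*Raising one conjectured load.* Let $q'$ be obtained from $q$ by raising $q_e$ by $s>0$. Put $x=X_i(q)$ and $x'=X_i(q')$, and let $p,p'$ be the corresponding gradient vectors.

Each $\mu_{i,k}$ is nondecreasing in both arguments. Hence every $k\in R=\{k:p'_k<p_k\}$ has $x'_k<x_k$. Lemma 9 forces $R=\emptyset$, so $p'\ge p$.

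For $k\ne e$ this gives $x'_k\ge x_k$. Since $x'(E)=x(E)$, it follows that $x'_e\le x_e$. Moreover,
$$0\le p'_e-p_e\le(1+D)\Lambda s-\frac{x_e-x'_e}{\Lambda}.$$
So $x_e-x'_e\le Hs$, where $H=(1+D)\Lambda^2$. In particular, $X_i$ is $2H$-Lipschitz.

*The contraction.* Put $\gamma=1/(1+nH)$ and
$$F(q)=(1-\gamma)q+\gamma\sum_iX_i(q).$$
This map sends $[0,D]^E$ to itself. When $q_e$ rises by $s$, the coordinate $F_e$ changes by at least $(1-\gamma)s-\gamma nHs=0$. The other coordinates of $F$ do not fall. The sum of all coordinates rises by exactly $(1-\gamma)s$. Therefore
$$\|F(q')-F(q)\|=(1-\gamma)s.$$
Changing one coordinate at a time shows that $F$ is a $(1-\gamma)$-contraction in ℓ₁. Banach's theorem gives the existence and uniqueness of $x^*$.

*Evaluating $F$.* Replace $a_{i,e}(q_e)$ and $b_{i,e}(q_e)$ by rationals with error at most $\xi<1/\Lambda$. Let $\tilde x\in B_i$ be the exact minimizer of the resulting quadratic, computed by (F2), and let $x=X_i(q)$. Adding the first-order conditions for $x$ and $\tilde x$ gives
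$$\Lambda^{-1}\|\tilde x-x\|_2^2\le(1+D)\,\xi\,\|\tilde x-x\|.$$
Hence $\|\tilde x-x\|\le m\Lambda(1+D)\xi$. So $X_i$ and $F$ can be evaluated in time polynomial in the input size and the number of bits requested.

*The algorithm.* Apply Theorem 1 to the map $y\mapsto F(Dy)/D$ to find $q$ with $\|q-t^*\|\le\varepsilon/(4nH)$. This takes polynomial time, because $\log(1/\gamma)=O(\log(2nD\Lambda))$. Then $\sum_i\|X_i(q)-x_i^*\|\le\varepsilon/2$. Output a feasible approximation of each $X_i(q)$ with error at most $\varepsilon/(2n)$. ∎

### Proof of Theorem 2

**(b)** Take $a_{i,e}=c_{i,e}$, $b_{i,e}=c'_{i,e}$ and $\Lambda=L$. Then $\mu_{i,e}$ is the marginal cost of player $i$ on resource $e$. Since $C_i$ is convex in $x_i$, condition (7) characterizes Nash equilibria. Apply Proposition 10.

**(a)** Extend each cost function beyond $D$ with slope $L$. It remains convex, nondecreasing and $L$-Lipschitz. Put $\eta=\varepsilon/(8mD^2L)$ and
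$$a_{i,e}(t)=c_{i,e}(t+\eta),\qquad b_{i,e}(t)=\frac{c_{i,e}(t+\eta)-c_{i,e}(t)}\eta+\eta.$$
Convexity makes $b_{i,e}$ nondecreasing, and Proposition 10 applies with $\Lambda=2L/\eta$. Let $x^*$ be the solution of (7).

Fix $i$ and $e$, and write $z=x^*_{i,e}$. The function
$$\psi(y)=y\,c_{i,e}(y+t^*_e-z)$$
is convex and nondecreasing for $y\ge0$. Its chord over $[z,z+\eta]$ has slope
$$k=\mu_{i,e}(z,t^*_e)-\eta z\in[0,3DL].$$
Outside $[z,z+\eta]$, the graph of $\psi$ lies on or above the line through this chord. Inside, $\psi(y)\ge\psi(z)$. So for all $y\ge0$,
$$\psi(y)-\psi(z)\ge k(y-z)-k\eta.$$

Sum over $e$ and use (7). For every $y\in B_i$,
$$C_i(y,x^*_{-i})-C_i(x^*)\ge-\eta D^2-3mDL\eta\ge-\varepsilon/2.$$
Each $C_i$ is $2DL$-Lipschitz on feasible profiles. So at any feasible profile within distance $\varepsilon/(8DL)$ of $x^*$, no player can gain more than $\varepsilon$. Proposition 10 computes such a profile.

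**(c)** Take $\eta=\varepsilon/(2D^2)$, $a_{i,e}=c_{i,e}$, $b_{i,e}\equiv\eta$ and $\Lambda=L/\eta$. By (7), for all $i$ and $y\in B_i$,
$$\sum_ec_{i,e}(t^*_e)(x^*_{i,e}-y_e)\le\eta D^2=\varepsilon/2.$$
The left side is a $2DL$-Lipschitz function of the profile. So it suffices to approximate $x^*$ to within $\varepsilon/(4DL)$. ∎

## 5. Remarks

The algorithm of Theorem 1 makes $O(d^8\log^6(2d/\varepsilon))$ oracle calls. We have not optimized this bound, and the method of [11] uses fewer queries.

Together with Haslebacher's reduction [13], Theorem 1 gives another proof of the theorem of Fan and Kim [14] that ARRIVAL is in P.

The proof uses that the domain is a box. It also uses the ℓ₁-norm in an essential way, both for the constant sign vector in Section 2 and in Lemma 5. It does not settle $\ell_p$-contractions for finite $p>1$ other than the even integers.

## References

1. T. Harks and V. Timmermans. Uniqueness of equilibria in atomic splittable polymatroid congestion games. arXiv:1512.01375.
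2. T. Harks. Uniqueness, proximity, and scaling in atomic splittable polymatroid congestion games. arXiv:2611.25757.
3. T. Harks and V. Timmermans. Computing equilibria in atomic splittable polymatroid congestion games with convex costs. arXiv:1808.04712.
4. U. Bhaskar and P. R. Lolakapuri. Equilibrium computation in atomic splittable routing games with convex cost functions. arXiv:1804.10044; ESA 2018.
5. M. Hajiaghayi and M. Mahdavi. Sharp complexity thresholds for network Cournot competition. arXiv:2611.24931.
6. M. Klimm and P. Warode. Complexity and parametric computation of equilibria in atomic splittable congestion games via weighted block Laplacians. *SIAM J. Comput.* 54(5), 2025.
7. C. Daskalakis and C. Papadimitriou. Continuous local search. SODA 2011.
8. K. Sikorski, C. W. Tsay and H. Woźniakowski. An ellipsoid algorithm for the computation of fixed points. *J. Complexity* 9, 1993.
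9. C. Daskalakis, G. Farina and B. H. Zhang. Polynomial-time computation of $\ell_p$-contraction fixed points for even $p$. arXiv:2607.23863.
10. OpenAI. Strongly polynomial linear programming. Preprint, 2026. See also J. Fearnley, How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time, arXiv:2612.02217.
11. S. Haslebacher, J. Lill, P. Schnider and S. Weber. Query-efficient fixpoints of $\ell_p$-contractions. FOCS 2025.
12. J. Fearnley, S. Gordon, R. Mehta and R. Savani. Unique end of potential line. *J. Comput. Syst. Sci.* 114, 2020.
13. S. Haslebacher. ARRIVAL: Recursive framework & $\ell_1$-contraction. ICALP 2025.
14. C. Fan and J. Kim. A polynomial-time algorithm for ARRIVAL. arXiv:2611.33785.
15. B. H. Zhang, I. Anagnostides, G. Farina and T. Sandholm. Efficient Φ-regret minimization with low-degree swap deviations in extensive-form games. NeurIPS 2024.
16. S. Fujishige. *Submodular Functions and Optimization*, 2nd edition. Elsevier, 2005.
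17. M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
18. K. Murota. *Discrete Convex Analysis*. SIAM, 2003.
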